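\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
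\newcommand{\et}{{\rm \acute{e}t}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Isoc}{Isoc}

\begin{document}
\title{Isocrystals on simply connected open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend de Jong's conjecture on isocrystals to smooth varieties which need not be proper, and prove the extension. If the \'etale fundamental group is trivial, every overconvergent isocrystal with quasi-unipotent monodromy is constant. If there is a good compactification and the tame fundamental group is trivial, every isocrystal with logarithmic poles is constant, whatever its exponents. The main step shows that any non-empty closed set of isocrystals which is stable under Frobenius contains an $F$-isocrystal.
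\end{abstract}

\tableofcontents

\section*{Introduction}

The topological fundamental group of a smooth connected complex variety is finitely generated, and finitely generated linear groups are residually finite. So, by the argument of Mal\v{c}ev \cite{Ma} and Grothendieck \cite{Gr}, a variety without non-trivial finite \'etale coverings carries no non-constant flat connection with regular singularities. Projectivity plays no role in this statement.

\medskip

In characteristic $p>0$ there is no discrete group to link the two sides. On smooth projective varieties, the analogue for $\cO$-coherent $\mathcal D$-modules was conjectured by Gieseker and proved by Esnault and Mehta \cite{EM}. The analogue for isocrystals was conjectured by de Jong. Esnault and Shiho \cite{ES1} proved it for convergent isocrystals whose constituents have rank one, and for all convergent isocrystals when $\mu_{\max}(\Omega^1)\le 0$. In \cite{ES2} they added Gau\ss--Manin isocrystals and, under a slope condition, isocrystals with locally free lattices. For $F$-isocrystals over a finite field, the statement follows from the existence of $\ell$-adic companions \cite[Prop.~4.2.2]{Ke22}. On open varieties, Katsigianni \cite{Kat} treated isocrystals of rank one with logarithmic poles.

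\medskip

Our main theorem needs no assumption on the rank, on $\Omega^1$ or on a Frobenius structure, and it does not require the variety to be proper.

\begin{thm}\label{main}
Let $U$ be a smooth connected variety over an algebraically closed field $k$ of characteristic $p>0$.
\begin{itemize}
\itemsep0em
\item[(1)] If $\pi_1^{\et}(U)$ is trivial, every quasi-unipotent overconvergent isocrystal on $U$ is constant.
\item[(2)] Suppose that $U=X\setminus D$, with $X$ smooth projective and $D$ a simple normal crossings divisor. If the tame fundamental group $\pi_1^t(U)$ is trivial, every isocrystal on $U$ which extends to a logarithmic isocrystal on $(X,D)$ is constant.
\end{itemize}
\end{thm}

The terms are defined in Section~\ref{sec:prel}. Part (1) needs no good compactification and allows wild monodromy. It covers all convergent isocrystals on smooth proper varieties, projective or not. Part (2) assumes neither convergence nor any condition on the exponents, and its special case $D=\emptyset$ is de Jong's conjecture. Both parts follow from a relative statement, Theorem~\ref{thm:rel}. We do not know whether (1) holds for overconvergent isocrystals with arbitrary behaviour at infinity.

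\medskip

As in \cite{EM}, the plan is to find a periodic point of Frobenius on a moduli space. Following a proposal of Deligne, Frobenius has been realized as an analytic self-map $V$ of moduli of isocrystals on liftable varieties by Oh and Shimizu \cite{OS} and by Abe and Yu \cite{AY}. The latter express the number of periodic points by a Lefschetz formula. We have no lifting, and we need to know that a periodic point exists in an arbitrary invariant closed subset. This is Theorem~\ref{thm:frob}.

\medskip

Its proof rests on a closing lemma, Proposition~\ref{prop:closing}. Points over a local field are recurrent by compactness. On the locus where $V^n$ is close to the identity, the polarization is close to its own $q^n$-th power, hence almost flat. This yields a maximum principle with constants independent of $n$, which forces $V^n$ to have a fixed point as soon as one orbit returns closely enough. The way the Green function enters is modelled on Ueda's study of Fatou sets \cite{Ue}. Companions then turn the periodic point into a representation of the fundamental group.

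\section{Preliminaries}\label{sec:prel}

Let $k$ be a perfect field of characteristic $p$, let $W=W(k)$ and $K=W[1/p]$. A {\it good pair} $(X,D)$ consists of a smooth projective geometrically connected variety $X$ and a simple normal crossings divisor $D=\sum D_j$ with geometrically irreducible components. We put $U=X\setminus D$, fix $\cO_X(1)$, and write $P_X$ for the Hilbert polynomial of $\cO_X$.

\medskip

Let $R$ be a $p$-adically complete $W$-algebra, either noetherian or killed by a power of $p$. A {\it crystal with coefficients in $R$} is a crystal of finite presentation on the logarithmic crystalline site of $(X,D)\otimes R/p$ over $R$. It is a {\it family} if it is flat over $R$. On a formal lift $\fX$ of an affine open of $(X,D)$, a crystal is a finitely presented module on $\fX\wh\otimes R$ with an integrable $R$-linear logarithmic connection of nilpotent $p$-curvature \cite[Thm.~6.2]{Ka}. Two lifts are compared over a PD-envelope which is flat over both. Hence, for $R$ noetherian, kernels, cokernels and duals can be computed on the lifts, and a family is a crystal in perfect complexes. The cohomology of a crystal in perfect complexes is a perfect complex over $R$, compatible with base change.

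\medskip

Let $\cO$ be the ring of integers of a finite extension of $K$, with uniformizer $\pi$. A {\it logarithmic isocrystal} is an object $\cE=E[1/p]$ of the isogeny category of crystals with coefficients in $\cO$ which is locally free on the generic fibres of the lifts. It is {\it constant} if it is a sum of copies of the unit object. We call $E$ a {\it lattice} if it has no $\pi$-torsion, and we put $\ol E=E/\pi E$.

The residue $\res_j$ is an endomorphism of the crystal $E/E(-D_j)$. The coefficients of its characteristic polynomial are horizontal, hence constant along $D_j$; in a family they are functions on the base. Its eigenvalues are the {\it exponents}. We say that $\cE$ is {\it normalized} if its exponents lie in a $\Q$-subspace $\Sigma\subset\ol K$ with $\Sigma\cap\Q=0$. This holds if the residues are nilpotent.

\begin{lem}\label{lem:free}
Fix such a $\Sigma$. If $E[1/p]$ is torsion free on the lifts and its residues are killed by polynomials with roots in $\Sigma$, then it is a logarithmic isocrystal. The logarithmic isocrystals with exponents in $\Sigma$ form an abelian category of finite length.
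\end{lem}

\begin{proof}
Complete at a closed point of the generic fibre and take horizontal sections in the non-logarithmic directions. We get a module $M$ over $\ol K[[t_1,\dots,t_e]]$ with commuting operators $t_j\partial_j$. The eigenvalues on $M/(t)M$ lie in $\Sigma^e$, and those on $(t)M$ lie in $\Sigma^e+(\Z_{\ge0}^e\setminus0)$. So the sum $M_0$ of the generalized eigenspaces with eigenvalues in $\Sigma^e$ maps isomorphically to $M/(t)M$. The spaces $t^aM_0$ have disjoint sets of eigenvalues, and $t^a$ is injective. Thus $M=M_0[[t]]$, functorially in $M$.
\end{proof}

We write $F$ for the absolute Frobenius, which acts on the coefficients $W$ by $\sigma$. If $k=\F_q$, we write $F_q$ for the $q$-th power Frobenius, which acts linearly on any coefficients. Pull-back by either is exact. It multiplies the exponents by $p$ (up to $\sigma$), respectively by $q$.

\begin{lem}\label{lem:F}
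Frobenius pull-back preserves $\dim H^0$, both on $(X,D)$ and on $U$. So an isocrystal on $U$, or a normalized logarithmic isocrystal, is constant if and only if its pull-back is.
\end{lem}

\begin{proof}
Choose local coordinates $t_j$, each a unit or an equation of a component of $D$, and lift Frobenius by $t_j\mapsto t_j^p$. Then $F^*M=\bigoplus_{0\le a_j<p}t^aM$. The operator $t_j\partial_j$ acts on $t^aM$ by $a_j+p\nabla(t_j\partial_j)$, which is invertible if $a_j\neq0$.
\end{proof}

An overconvergent isocrystal on a smooth variety $U$ is {\it quasi-unipotent} if there are a good pair $(X',D')$ and an alteration $X'\setminus D'\to U$ such that its pull-back extends to a convergent logarithmic isocrystal with nilpotent residues. All overconvergent $F$-isocrystals are quasi-unipotent \cite{Ke11}. We use the following known facts.

\begin{itemize}
\item[(A)] On a good pair, the convergent logarithmic isocrystals with nilpotent residues embed fully faithfully into the overconvergent isocrystals on $U$, with image stable under subquotients \cite[Prop.~3.2.20, Thm.~6.4.5]{Ke07}. They also embed fully faithfully into the logarithmic isocrystals \cite[Thm.~5.3.1]{Sh}. A logarithmic isocrystal with nilpotent residues and a Frobenius structure is convergent, by Dwork's trick and \cite[Lem.~6.3.4]{Ke07}.
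\item[(B)] Overconvergent isocrystals satisfy finite \'etale descent. Pull-back along a finite universal homeomorphism is fully faithful \cite{Laz}, and so is restriction to a dense open subset of a smooth variety \cite[Thm.~5.2.1]{Ke07}.
\item[(C)] Let $U$ be smooth over $\F_q$ and $\ell\ne p$. An irreducible overconvergent $F$-isocrystal with coefficients in $\ol\Q_p$ has, after a constant twist, a determinant of finite order. It then has a companion, that is, a lisse $\ol\Q_\ell$-sheaf with the same Frobenius polynomials at closed points. The companion is irreducible and pure. It is tame if the $F$-isocrystal is as in (A). On either side, the Frobenius polynomials determine the semisimplification. See \cite{AE} and \cite{Ke22}.
\end{itemize}

\section{Statement of the main results}

Theorem~\ref{main} is deduced in Section~\ref{sec:main} from the next result. In it, the fundamental group need not be trivial.

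\begin{thm}\label{thm:rel}
Let $(X,D)$ be a good pair over an algebraically closed field $k$ of characteristic $p>0$. Let $f_j:Y_j\to U$ be finitely many morphisms from smooth projective connected varieties. Assume that the images of the $\pi_1^{\et}(Y_j)$ generate $\pi_1^t(U)$ as a closed normal subgroup. If $\cE$ is a normalized logarithmic isocrystal and all $f_j^*\cE$ are constant, then $\cE$ is constant.
\end{thm}

Now let $(X,D)$ be any good pair over $\F_q$. Let $\Isoc_r$ be the set of isomorphism classes of logarithmic isocrystals of rank $r$ with nilpotent residues and coefficients in $\ol K$, that is, in some finite extension of $K$. An $\cO$-algebra is {\it admissible} if it is flat and topologically of finite type. We call $\cP\subset\Isoc_r$ {\it closed} if the following holds for some $\cO$: for each family over an admissible $\cO$-algebra $B$ with all fibres in $\Isoc_r$, the points with fibre in $\cP$ are the $\ol K$-points of a closed subscheme of $\Spec B[1/p]$.

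\begin{thm}\label{thm:frob}
Let $\cP\subset\Isoc_r$ be non-empty, closed and stable under $F_q^*$. Then $\cP$ contains a semisimple $\cE$ such that $(F_q^n)^*\cE\cong\cE$ for some $n>0$.
\end{thm}

Multiplying the class of an extension of lattices by a variable $t$ gives a family over $\cO\langle t\rangle$. Its fibre at $0$ is the split extension, and its other fibres are isogenous to the given one. So a closed set is stable under semisimplification.

\section{Lattices and their moduli}

For $D=\emptyset$ the next proposition follows from the theorem of Bhatt \cite{Bh}, which extends \cite{ES1,ES2}. Our proof carries the residue formula of \cite[App.~B]{EV86} over to the de Rham--Witt complex.

\begin{prop}\label{prop:chern}
Let $E$ be a lattice in a normalized logarithmic isocrystal of rank $r$. Then $\ol E$ has Hilbert polynomial $rP_X$.
\end{prop}

\begin{proof}
We may assume that $k$ is algebraically closed and that the exponents lie in $\cO$. The class of $\ol E$ in $K_0(X)$ is independent of the lattice, as in the proof of \cite[Prop.~3.1]{ES1}. So we take $E$ reflexive on the lifts. Then $\ol E$ is torsion free, and $E/E(-D_j)$ has no $\pi$-torsion. By Riemann--Roch, and after pulling back to the flag bundle of $T_X$, it is enough to show that $\int\ch_i(\ol E)\,\alpha=0$ for $i>0$ and $\alpha$ a product of first Chern classes of line bundles.

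Let $Y$ be smooth and projective of dimension $e$, and put $Y_n=W_n(Y)\otimes_W\cO$. The derivation $W_n\cO_Y\to W_n\Omega^1_Y$ attaches to a perfect complex $P$ on $Y_n$ an Atiyah class $\at(P):P\to P\otimes^LW_n\Omega^1_Y[1]$. We represent first Chern classes by $d\log$ of Teichm\"uller lifts. With the appropriate sign convention, for $\alpha$ of degree $e-i$,
\begin{equation}\label{eq:cw}
\int_Y\tr(\at(P)^i)\,\alpha=i!\int_Y\ch_i(P|_Y)\,\alpha
\quad\text{in }H^e(Y,W_n\Omega^e_Y)\otimes\cO=\cO/p^n.
\end{equation}
Indeed, $Y_n$ is projective and both sides are additive in $P$. So we may assume that $P$ and the line bundles are pulled back along a map $\phi$ from $Y_n$ to a product $\mathbb G$ of Grassmannians. On $\mathbb G$, Hodge and de Rham cohomology agree, and $\tr(\at^i)=i!\ch_i$. The map $\phi^*:\Omega^\bullet_{\mathbb G}\to W_n\Omega_Y^\bullet\otimes\cO$ induces the pull-back in crystalline cohomology. In degree $2e$ it is given by the map on $H^e(\Omega^e)$, because $W_n\Omega_Y^{>e}=0$. Since crystalline Chern numbers are the usual ones, \eqref{eq:cw} follows.

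Give $X_n$ the Teichm\"uller logarithmic structure \cite{HK}, and let $P$ be the derived value of $E$ on $X_n$. The crystal structure gives $P$ a connection with values in $W_n\Omega^1_X(\log D)$. Hence, up to sign, $\at(P)$ is the image of $(\res_j)_j$ under the boundary map of
\[
0\to W_n\Omega^1_X\to W_n\Omega^1_X(\log D)\to\textstyle\bigoplus_jW_n\cO_{D_j}\to0 .
\]
Substituting this for one factor of $\at(P)^i$, we get
\[
\int_X\tr(\at(P)^i)\,\alpha=\pm\sum_j\int_{D_j}\tr\big(\res_j\circ\at(P|_{(D_j)_n})^{i-1}\big)\,\alpha .
\]
The kernels of suitable polynomials in $\res_j$ filter the crystal $E/E(-D_j)$. Each graded piece $Q$ has no $\pi$-torsion, and $\res_j$ acts on it as an exponent $\beta_Q$. The lifts of $D_j$ are regular, so the derived value of $Q$ on $(D_j)_n$ is perfect. Now apply \eqref{eq:cw} on $X$ and on the $D_j$, and let $n\to\infty$:
\[
i\int_X\ch_i(\ol E)\,\alpha=\pm\sum_{j,Q}\beta_Q\int_{D_j}\ch_{i-1}(\ol Q)\,\alpha .
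\]
The left side lies in $\Q$ and the right side in $\Sigma$. So both vanish.
\end{proof}

\begin{lem}\label{lem:refl}
Let $E$ be a crystal of rank $r$ without $\pi$-torsion, such that $\ol E$ is torsion free with Hilbert polynomial $rP_X$. If the residues are nilpotent at the generic points of $D$, then $E[1/p]$ is a logarithmic isocrystal with nilpotent residues.
\end{lem}

\begin{proof}
The restriction of $E^{\vee\vee}$ to $D_j$ is torsion free, so Lemma~\ref{lem:free} applies to $E^{\vee\vee}$. By Proposition~\ref{prop:chern}, the reductions of $E$ and $E^{\vee\vee}$ have the same Hilbert polynomial. Hence $E^{\vee\vee}/E$ is killed by a power of $p$.
\end{proof}

Below, {\it semistable} means torsion free and Gieseker semistable as a module with logarithmic connection.

\begin{prop}\label{prop:langton}
A normalized logarithmic isocrystal with coefficients in $\cO$ has a lattice over $\cO$ with semistable reduction.
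\end{prop}

\begin{proof}
Start from a reflexive lattice and run Langton's algorithm \cite[Thm.~2.B.1]{HL} with horizontal subsheaves, as in \cite[Prop.~4.1]{ES1}. Each step replaces $E$ by the kernel of $E\to\ol E/N$, with $N$ a maximal destabilizing subobject. Suppose that the algorithm does not stop. Then the quoted proof produces a lattice $E$ and a quotient crystal $Q$, flat over $\cO$, with $\ol Q=\ol E/N$ torsion free and $N$ destabilizing. By Lemma~\ref{lem:free}, $\ker(E\to Q)$ is a lattice in a normalized logarithmic isocrystal. Its reduction is $N$, which contradicts Proposition~\ref{prop:chern}.
\end{proof}

We also need moduli over a base. Let $A$ be $W$ or the $p$-adic completion of a smooth $\Z_p$-algebra, and let $(X,D)$ be a smooth family of good pairs over $A/p$. The definition of crystals extends to $A$-algebras $R$, using local lifts over $A$. We assume that the modules $H^0(X,F^*S^i\Omega^1_X(\log D))$, $1\le i\le r$, are free and compatible with base change, and we fix bases.

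For $R$ killed by a power of $p$, let $\wh\cM(R)$ be the groupoid of families over $R$ whose geometric fibres are semistable with Hilbert polynomial $rP_X$. Such a family is locally free outside a fibrewise codimension two. So the characteristic polynomial of its $p$-curvature is defined, and its $i$-th coefficient has coordinates $a_{i\kappa}\in R/p$. These are nilpotent. Let $\cI$ be the ideal generated by $p$ and lifts $\wt a_{i\kappa}$.

\begin{prop}\label{prop:stack}
The substacks of $\wh\cM$ defined by $\cI^n=0$ are algebraic and of finite type over $A$. The substack $\cN$ defined by $\cI=0$ is the quotient of a quasi-projective scheme by a general linear group, and its GIT quotient is projective over $A/p$.
\end{prop}

\begin{proof}
The stack $\cN$ is the zero fibre of the $p$-Hitchin map on the stack of semistable modules over the Lie algebroid $T_X(-\log D)$. So the second claim is Langer's construction of the moduli space, together with the properness of this map \cite[Thm.~1.1]{La14}, \cite[\S5]{La21}.

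For the first claim we use Artin's criterion in the form of \cite[Thm.~A]{Ha}. It asks for limit preservation, homogeneity, effectivity of formal objects, and coherence of the functors of automorphisms, deformations and obstructions. The first two conditions are local on $X$. They hold as for flat modules, because the Taylor series which glue the lifts are finite modulo $\cI^n$.

For a family $E$ over $R$ and an $R$-module $M$, automorphisms, deformations and obstructions lie in $\Ext^i(E,E\otimes M)$ for $i=0,1,2$. These groups are the cohomology of $R\Gamma_{\rm crys}(R\mathcal Hom(E,E))\otimes^LM$, and the first factor is perfect. The equations $\cI^n=0$ add a second obstruction, in the cokernel of a natural map $\Ext^1\to M^{\oplus m}$. All these functors are coherent.

Finally, a formal family $E$ over a complete local ring $R$ is a finite iterated extension of the $p^iE/p^{i+1}E$. These are coherent sheaves with connection on the formal completion of $X\otimes R/p$, so they are algebraizable. The extensions are algebraizable as well: $\Ext^1$ of crystals commutes with completion, by the theorem on formal functions applied to de Rham complexes. Finite type is inherited from $\cN$.
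\end{proof}

Lifting a smooth affine cover of $\cN$ step by step, we obtain a smooth cover $\Spf\wh B\to\wh\cM$, with $\wh B$ noetherian and $\cI$-adically complete. Points of the generic fibre of a formal stack will always be taken on such a chart.

The next lemma replaces the proper mapping theorem. Here $A=W(\F_q)$, and $\varpi$ is a uniformizer of $\cO$.

\begin{lem}\label{lem:fin}
Let $B$ be an admissible $\cO$-algebra. Let $\cY\to\Spf B$ be a $p$-adic formal stack, flat over $\cO$, whose reduction modulo $\varpi$ is projective over $\cN\times\Spec B/\varpi$. Then coherent sheaves on $\cY$ have finite cohomology modules over $B$. The image of the generic fibre of $\cY$ is Zariski closed in the affinoid space of $B[1/p]$.
\end{lem}

\begin{proof}
Let $G$ be a reductive group over a field, acting on a finitely generated algebra $R$, and let $M$ be a finite equivariant $R$-module. Then each $H^i(G,M)$ is finite over $R^G$ \cite{TvdK}. With Proposition~\ref{prop:stack}, this gives the finiteness for sheaves killed by $\varpi$. The general case follows by Nakayama's lemma, since $R\Gamma$ is derived $\varpi$-complete.

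We claim that the image is the support of $H^0(\cY,\cO_\cY)[1/p]$. It is clearly contained in it. Let $\mathfrak m=(f_1,\dots,f_m)$ be a maximal ideal of $B[1/p]$ with empty fibre. Then the Koszul complex of the $f_i$ on $R\Gamma(\cY,\cO_\cY)[1/p]$ is acyclic. Localize at $\mathfrak m$ and apply Nakayama's lemma to one $f_i$ at a time. We find that $R\Gamma(\cY,\cO_\cY)_{\mathfrak m}=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:frob}}

We may enlarge $\F_q$ and $\cO$, and we assume $\dim X>0$. Put $L=\cO[1/p]$ and $\delta=|p|^{1/r}$. We take $L$ so ramified that $\delta<|\varpi|$. For a lattice, put $\|a\|=\max|\wt a_{i\kappa}|^{1/i}$ and $\nu=\max(\delta,\|a\|)$. The number $\nu$ does not depend on the lifts $\wt a_{i\kappa}$.

\medskip

We first restrict to a curve. The sheaves in $\cN$ form a bounded family. So there is an $e$ such that each of them is locally free outside a hypersurface of degree $e$. Choose a smooth geometrically connected curve $C\subset X$, transversal to $D$, such that restriction to $C$ is injective on $H^0(\cO_X(e))$ and on the symmetric forms $H^0(F^*S^i\Omega^1_X(\log D))$, $i\le r$. For this it suffices to prescribe finitely many points and tangent directions of $C$.

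Every sheaf in $\cN$ is then locally free at the generic point of $C$. For a lattice $G$ on $C$ we define $\|a\|$ and $\nu$ using the Gauss norm at that point. By the injectivity, a semistable lattice on $X$ and its restriction to $C$ have the same $\nu$.

\begin{lem}\label{lem:nu}
The number $\nu(G)$ depends only on the semisimplification of $G[1/p]$. Moreover $\nu(F_q^*G)=\delta$.
\end{lem}

\begin{proof}
Complete $G$ at the generic point of $C$, and let $\partial=d/dt$ for a coordinate $t$. Write $\nabla(\partial)^p=\Lambda+p\Lambda'$, where $\Lambda$ is a linear lift of the $p$-curvature and $\|\Lambda\|,\|\Lambda'\|\le1$. The spectral radius of $\Lambda$ is at most $\nu$, with equality if $\nu>\delta$. By Cayley--Hamilton, $\|\Lambda^m\|\le\nu^{m-r+1}$. For the equivalent norm $\|v\|'=\sup_m\nu^{-m}\|\Lambda^mv\|$ we get
\[
\|\Lambda\|'\le\nu,\qquad \|p\Lambda'\|'\le|p|\nu^{1-r}\le\delta .
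\]
Hence $\nu$ is the maximum of $\delta$ and the spectral radius of $\nabla(\partial)^p$. That radius depends only on the semisimplification. Finally, $F_q^*G$ has zero $p$-curvature modulo $p$.
\end{proof}

Lift $(C,C\cap D)$ to a curve $\wt C$ with a divisor over $W$. By Grothendieck's existence theorem, crystals on $C$ are sheaves with logarithmic connection on $\wt C$. In characteristic zero, a logarithmic connection with nilpotent residues is semistable of degree $0$. Let $M_C\subset\PP^N_L$ be the quasi-projective moduli space of semistable logarithmic connections of rank $r$ and degree $0$ on $\wt C_L$ \cite[Thm.~4.7]{Si}, \cite{La14}. A family $G$ on $C$ with nilpotent residues defines a map $\rho(G)$ from the generic fibre of its base to $M_C$. The value of this map at a point records the semisimplification of the fibre.

By the construction of $M_C$, we can choose the embedding so that $\cO(1)$ pulls back to the generic fibre of
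\[
\theta(G)=\det R\Gamma(\wt C,G\otimes u),
\]
where $u\in K_0(\wt C)$ satisfies $\chi(u)=0$. The class $F_{q*}u-qu\in K_0(C)$ has rank and Euler characteristic zero, so it lies in the finite group ${\rm Pic}^0(C)(\F_q)$. Replacing $u$ by a multiple, we assume that $F_{q*}u=qu$. By the projection formula, on any base,
\begin{equation}\label{eq:theta}
\theta(F_q^*G)\cong\theta(G)^{q}\quad\text{modulo }p .
\end{equation}

For a single lattice $G$, the line $\cO(1)_{\rho(G)}$ carries the norm defined by $\theta(G)$ and the standard norm. Let $g(G)$ be the logarithm of their ratio.

\begin{lem}\label{lem:gamma}
The number $\gamma=g(F_q^*G)-q\,g(G)$ depends only on the point $\rho(G)$.
\end{lem}

\begin{proof}
Two lattices in one isocrystal are joined by inclusions whose cokernels $Q$ are killed by a uniformizer. Across such an inclusion, $g(G)$ changes by a fixed multiple of $\chi(Q\otimes u)$, and $g(F_q^*G)$ by the same multiple of $\chi(F_q^*Q\otimes u)=q\chi(Q\otimes u)$. So $\gamma$ is independent of the lattice.

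Next consider the family over the closed unit disc which splits an extension. Along it $\rho$ is constant and $\theta$ is free. So $g$ is the logarithm of the absolute value of a unit on the disc, and is constant. The same holds after applying $F_q^*$.
\end{proof}

We now build the space on which Frobenius acts. On the charts of $\wh\cM\otimes\cO$, adjoin the functions $b_{i\kappa}=\wt a_{i\kappa}/\varpi^i$, complete, and remove the $\varpi$-torsion. This gives a quasi-compact $p$-adic formal stack. Since $|p|<|\varpi|^r$, the $b_{i\kappa}$ are globally defined modulo $\varpi$, and they embed the special fibre as a closed substack of $\cN\times\mathbb A^h$. The points of this stack are the semistable lattices with $\nu\le|\varpi|$. We modify it three times.
\begin{itemize}
\itemsep0em
\item[(i)] Pass to the reduced flat closed substack whose generic fibre is the locus where the residues are nilpotent and the fibre lies in $\cP$. This is possible by Lemma~\ref{lem:refl}.
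\item[(ii)] Restrict the universal family to $\wt C$, and take the closure of the generic fibre in the relative Quot scheme. The restriction modulo $\varpi$-torsion is now a flat family $G$ on $C$.
\item[(iii)] Blow up an open ideal, so that $\rho=\rho(G)$ extends to a map to the formal completion of $\PP^N_\cO$.
\end{itemize}
Call the result $\cM$. Its special fibre is projective over $\cN\times\mathbb A^h$.

We view rigid spaces as Berkovich spaces. The loci $\nu=|\varpi|$ and $\nu=\delta$ in the generic fibre of $\cM$ are quasi-compact, so their images under $\rho$ are compact. Let $\cU\subset\PP^{N,\rm an}_L$ be the complement of the first image, and let $Z_0$ be the second image. By Lemma~\ref{lem:nu}, the fibre product of the two loci over $\PP^N$ has no classical point, so it is empty. Thus $Z_0\subset\cU$.

Let $\Gamma\to\cU$ be a morphism from a quasi-compact space, with a formal model $\cG$ mapping to $\PP^N_\cO$. A {\it model over $\cG$} is an admissible blow-up of the reduced flat part of $\cM\times_{\PP^N}\cG$. On its generic fibre $|b_{i\kappa}|<1$, so the $b_{i\kappa}$ are nilpotent modulo $\varpi$. Therefore Lemma~\ref{lem:fin} applies to a model, and to its closed flat substacks, over each affine open of $\cG$.

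\begin{prop}\label{prop:Z}
The image $Z$ of $\rho$ in $\cU$ is a closed analytic subset. Frobenius pull-back induces a map $V$ from the $\ol K$-points of $Z$ to those of $Z_0$, and $Z_0\neq\emptyset$. The graph of $V^n$ is a closed analytic subset of $Z\times Z$, finite over the first factor. There is a constant $c_0$ such that, for all lattices $G$ with $\rho(G)\in Z$ and all $n$,
\begin{equation}\label{eq:green}
|g((F_q^n)^*G)-q^ng(G)|\le c_0(q^n-1).
\end{equation}
\end{prop}

\begin{proof}
The first claim is Lemma~\ref{lem:fin}. If $\cE\in\cP$, then $F_q^*\cE\in\cP$ has a semistable lattice by Proposition~\ref{prop:langton}, and $\nu=\delta$ for this lattice by Lemma~\ref{lem:nu}. It thus gives a point of $Z_0$. As $F_q^*$ is exact, this point depends only on $\rho(\cE)$.

For the graph, blow up so that $\rho((F_q^n)^*G)$ extends, and apply Lemma~\ref{lem:fin} over $\cG\times\PP^N$. The graph is proper and bijective over $Z$, hence finite.

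The function $\gamma$ is bounded on $Z$, since $\cM$ is quasi-compact. By Lemma~\ref{lem:gamma}, the expression in \eqref{eq:green} is $\sum_{i<n}q^{n-1-i}\gamma(V^i\rho(G))$.
\end{proof}

\begin{prop}\label{prop:fibre}
Up to isomorphism, only finitely many semisimple $\cE\in\cP$ lie over a given classical point $y\in Z$.
\end{prop}

\begin{proof}
Let $\cY$ be a model over $y$, with universal family $E$. Every $\cE\in\cP$ over $y$ occurs in it, by Proposition~\ref{prop:langton} and Lemma~\ref{lem:nu}. Choose an $\cO$-point $x$ of a local lift of $U$. Put $\cF=\mathcal Hom(E_x,E)$, where $E_x$ is the restriction of $E$ to $x\times\cY$.

For each local lift $\fX$, the modules $H^i(\fX\times\cY,\cF)$ are finite over $\cO(\fX)\otimes\cO$ by Lemma~\ref{lem:fin}, and they carry a connection. For $i=0$ they glue to a crystal. Since $\cF[1/p]$ is locally free with nilpotent residues, Lemma~\ref{lem:free} shows that this crystal defines a logarithmic isocrystal $\mathcal R$ with nilpotent residues. All the $H^i[1/p]$ are locally free near $x$, because they have a connection. By base change, $\mathcal R_x={\rm End}_\cY(E_x)[1/p]$, and this contains the identity.

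At a classical point of $\cY$ with fibre $\cE$, evaluation gives a morphism $\mathcal R\otimes\cE_x\to\cE$. It is surjective at $x$, hence surjective. So the constituents of $\cE$ are among the finitely many constituents of $\mathcal R\otimes\ol K$.
\end{proof}

The following maximum principle is the main tool for the closing lemma. A line bundle on a model defines a norm on its generic fibre.

\begin{lem}\label{lem:max}
Let $\Gamma\to Z$ be a morphism from a connected normal quasi-compact separated curve, and let $\cY$ be a model over a formal model $\cG$ of $\Gamma$. Let $\cH$ be a line bundle on $\cY$ which is globally generated on the reduced special fibre $Y$. Let $\Psi\ne0$ be a section of $\cH^{-1}$ on the generic fibre. Assume that $\|\Psi\|$ at a classical point depends only on its image in $\Gamma$. Then either $\sup\|\Psi\|$ is attained over the boundary $\partial\Gamma$, or $\partial\Gamma$ is empty and $\|\Psi\|$ is constant.
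\end{lem}

\begin{proof}
Suppose that the supremum is not attained over $\partial\Gamma$. Replacing $\Psi$ by a scalar multiple of a power, we make it equal to $1$. After a blow-up, $\Psi$ extends to $\cY$. The points of $\partial\Gamma$ are those which reduce to the generic points of the non-proper components of the special fibre of $\cG$. So the reduction $\ol\Psi$ vanishes over these generic points.

Let $s\in H^0(Y,\cH)$. The function $s\ol\Psi$ on $Y$ vanishes outside the preimage of a proper closed subscheme $\Delta$ of the special fibre of $\cG$. Here ``proper'' means proper over the residue field. This preimage is projective over $\cN\times\Delta$, so its ring of functions is finite-dimensional. Hence $s\ol\Psi$ takes finitely many values, and its non-vanishing locus is open and closed. Since $\cH$ is generated by finitely many $s$, the same holds for $\ol\Psi$.

Thus $\cY=\cY_1\sqcup\cY_2$, with $\|\Psi\|=1$ on $\cY_1\ne\emptyset$ and $\|\Psi\|<1$ on $\cY_2$. The images of the two parts in $\Gamma$ are Zariski closed by Lemma~\ref{lem:fin}. They are disjoint by assumption, and they cover $\Gamma$. So $\cY_2$ is empty. Then $\|\Psi\|$ is constant, and $\partial\Gamma$ must be empty.
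\end{proof}

\begin{prop}\label{prop:closing}
The map $V$ has a periodic point.
\end{prop}

\begin{proof}
For points of $\PP^N$, put $d(x,x')=\max_{i,j}\|x_ix'_j-x_jx'_i\|$, using the standard norms.

\medskip

{\it Step 1: a recurrent point.} Enlarge $L$ so that $Z_0(L)\neq\emptyset$. This set is compact. The map $V$ sends it to itself and has closed graph, so it is continuous. By Birkhoff's theorem, $V$ has a recurrent point. Let $Z'$ be the Zariski closure in $Z$ of its forward orbit. It is stable under $V$, by Proposition~\ref{prop:Z}. The orbit contains a smooth point $x_0$ of $Z'$, and $x_0$ is recurrent as well.

Let $z$ be the dimension of $Z'$ at $x_0$. If $z=0$, then $x_0$ is periodic. So assume that $z>0$ and that $V$ has no periodic point. We will bound $d(x_0,V^nx_0)$ from below independently of $n>0$, which contradicts recurrence.

\medskip

{\it Step 2: choices independent of $n$.} Choose compact strictly analytic domains $T_0\subset T$ in $\cU$, with $Z_0\subset T_0$ and $T_0$ in the interior of $T$. Among the minors $x_ix'_j-x_jx'_i$ choose $w_1,\dots,w_z$ which generate the conormal sheaf $\Omega^1_{Z'}$ of the diagonal at $x_0$. Let $\cJ$ be the annihilator of the cokernel of $(w_i):\cO(-2)^z\to\Omega^1_{Z'}$. It does not vanish at $x_0$.

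The space $Z'\cap T$ has a formal model which is locally closed in an admissible blow-up of $\PP^N_\cO$. We extend $\cJ$ to a coherent ideal on this model, and write $\|\cJ\|$ for the maximum of the absolute values of local generators. There is a model $\cA$ of some $\cO(m)$ such that $\cJ\otimes\cA$ is globally generated modulo $\varpi$.

If $I$ is the ideal of the diagonal, then $\cJ I\subset(w_1,\dots,w_z)+I^2$ on the generic fibre. By quasi-compactness there is a constant $c_1\ge1$ with
\begin{equation}\label{eq:loj}
\|\cJ\|(x)\,d(x,x')\le c_1\max\big(\max_i\|w_i(x,x')\|,\ d(x,x')^2\big)
\end{equation}
for $x,x'\in Z'\cap T$. Choose $\epsilon\in|L^\times|$ with $c_1\epsilon<1$, so small that every point within distance $\epsilon$ of $T_0$ lies in $T_0$.

\medskip

{\it Step 3: a curve.} Fix $n$ and put $Q=q^n$. Let $S$ be the part of the graph of $V^n$ over $Z'\cap T$ on which
\[
d(x,V^nx)\le\epsilon\|\cJ\|(x).
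\]
Since $V^n$ has no fixed point, $d$ does not vanish on the graph. So $S$ is a compact strictly analytic domain on which $\cJ$ has no zero. As $V^nx\in Z_0$, the set $S$ lies over $T_0$. The graph has no boundary, so $d=\epsilon\|\cJ\|$ on $\partial S$.

We may assume that $(x_0,V^nx_0)\in S$; otherwise we already have a lower bound. Renumber so that $\|w_1\|$ is the largest of the $\|w_i\|$ at this point. There are scalars $\lambda_i$ with $|\lambda_i|\le1$ such that the $z-1$ equations $w_i=\lambda_iw_1$, $i\geq 2$, hold there. Their zero locus in $S$ has positive dimension at this point. Cutting with hyperplanes if necessary, we find an irreducible closed curve in it through the point. Let $\Gamma$ be its normalization. By \eqref{eq:loj} and $c_1\epsilon<1$, we have $\|\cJ\|\,d\le c_1\|w_1\|$ on $\Gamma$. Thus $w_1$ has no zero on $\Gamma$, and
\begin{equation}\label{eq:bdry}
\psi:=\|\cJ\|^2/\|w_1\|\le c_1/\epsilon\quad\text{on }\partial\Gamma .
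\end{equation}

\medskip

{\it Step 4: the maximum principle.} Choose a formal model $\cG$ of $\Gamma$ which maps to the model of $Z'\cap T$, on which both projections to $\PP^N$ extend, and on which $\cJ$ becomes invertible. Let $\cL_0$ and $\cL_n$ be the pull-backs of $\cO(1)$ by the two projections. On a model $\cY$ over $\cG$, put
\[
\cB=\cL_n\otimes\cL_0^{-1}\otimes\theta((F_q^n)^*G)^{-1}\otimes\theta(G)^{Q}.
\]
This is a model of the pull-back of $\cO(Q-1)$ by the first projection. Since $d<1$ on $\Gamma$, the bundles $\cL_0$ and $\cL_n$ agree on the reduced special fibre $Y$. Together with \eqref{eq:theta}, this shows that $\cB$ is trivial on $Y$. By Lemma~\ref{lem:gamma} and \eqref{eq:green}, the norm of $\cB$ descends to $\Gamma$, and it differs from the standard norm by a factor at most $e^{c_0(Q-1)}$.

First, $\partial\Gamma\ne\emptyset$. Indeed, take a linear form $s$ which vanishes at $x_0$ but not on all of $\Gamma$. The norm of the section $s^{Q-1}$ of $\cB$ is not constant, and Lemma~\ref{lem:max} applies to it.

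Now put
\[
\cH=\big(\cL_0\otimes\cL_n\otimes(\cJ\otimes\cA)^{2}\big)^{Q-1}\otimes\cB^{-2m}.
\]
It is globally generated on $Y$, and its generic fibre is that of $(\cL_0\otimes\cL_n)^{Q-1}$. So $\Psi=w_1^{-(Q-1)}$ is a section of $\cH^{-1}$ on the generic fibre. Its norm descends to $\Gamma$. The ratio of $\|\Psi\|$ to $\psi^{Q-1}$ is the square of the ratio of the norms of $\cA^{Q-1}$ and $\cB^{m}$. Hence there is a constant $c_2$, independent of $n$, with
\[
c_2^{-1}\psi\le\|\Psi\|^{1/(Q-1)}\le c_2\psi .
\]
This holds at classical points, and so everywhere by continuity. By Lemma~\ref{lem:max} and \eqref{eq:bdry}, $\psi\le c_1c_2^2/\epsilon$ on all of $\Gamma$. At $x_0$ this gives
\[
d(x_0,V^nx_0)\ge\|w_1(x_0,V^nx_0)\|\ge\frac{\epsilon\,\|\cJ\|(x_0)^2}{c_1c_2^2},
\]
which is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frob}]
Let $y\in Z$ be fixed by $V^n$. By Proposition~\ref{prop:fibre}, the semisimple members of $\cP$ over $y$ form a finite non-empty set. The map $\cE\mapsto((F_q^n)^*\cE)^{ss}$ sends this set to itself. So $((F_q^m)^*\cE)^{ss}\cong\cE$ for some member $\cE$ and some $m>0$. Comparing lengths, we see that the irreducible summands of $\cE$ stay irreducible under $(F_q^m)^*$. Hence $(F_q^m)^*\cE\cong\cE$.
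\end{proof}

\section{Proof of Theorem \ref{thm:rel}}

In the next two statements, $(X,D)$ and the $f_j$ are defined over a perfect field and satisfy the hypothesis of Theorem~\ref{thm:rel} over its algebraic closure.

\begin{lem}\label{lem:rigid}
Let $E$ be a family of rank $r$ over an admissible algebra $B$. Assume that its fibres are torsion free after inverting $p$, and that their reductions have Hilbert polynomial $rP_X$. The locus $T\subset\Spec B[1/p]$ where all $f_j^*E$ are constant is closed. The locus where $E$ is constant is open and closed in $T$.
\end{lem}

\begin{proof}
A fibre is constant if and only if $\dim H^0\ge r$, because the injection $\cO^r\to E$ given by $r$ independent horizontal sections is an isogeny by comparison of Hilbert polynomials. The same criterion holds on $Y_j$. So both loci are closed, by semicontinuity.

We next show that
\begin{equation}\label{eq:h1}
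H^1_{\rm crys}((X,D))_\Q\longrightarrow\textstyle\bigoplus_jH^1_{\rm crys}(Y_j)_\Q
\end{equation}
is injective. By hypothesis $H^1(U,\Q_\ell)$ injects into $\bigoplus H^1(Y_j,\Q_\ell)$. So $\prod\Alb(Y_j)$ surjects onto the semi-abelian Albanese variety of $U$. The latter is therefore proper and equal to $\Alb(X)$, and the components of $D$ are numerically independent. By the residue sequence, the source of \eqref{eq:h1} is $H^1_{\rm crys}(X)_\Q=H^1_{\rm crys}(\Alb X)_\Q$. Injectivity follows.

Give $T$ its reduced structure. Then $H^0(Y_j,f_j^*E)$ is locally free of rank $r$ on $T$ and commutes with base change. Let $t\in T$ be a closed point at which $E$ is constant. The base change of $E$ to $\cO_{T,t}/\mathfrak m_t^i$ is an iterated extension of constant isocrystals, and its pull-backs to the $Y_j$ are constant. By \eqref{eq:h1} it is constant. So the horizontal sections at $t$ lift to all orders, and $\dim H^0=r$ near $t$.
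\end{proof}

\begin{prop}\label{prop:finite}
Assume that the ground field is $\F_q$. If $\cE\in\Isoc_r$ and all $f_j^*\cE$ are constant, then $\cE$ is constant.
\end{prop}

\begin{proof}
Let $\cP\subset\Isoc_r$ be the set of counterexamples. It is closed by Lemma~\ref{lem:rigid} and stable under $F_q^*$ by Lemma~\ref{lem:F}. Suppose it is non-empty. Theorem~\ref{thm:frob} then gives a semisimple periodic member. Let $\cE_1$ be a non-constant irreducible summand of it. After enlarging $\F_q$, it has a Frobenius structure.

By (A), $\cE_1$ defines an overconvergent $F$-isocrystal on $U$. Let $\cF$ be an irreducible subobject, twisted so that its determinant has finite order. Let $\cL$ be its companion, which is tame and pure by (C). Each $f_j^*\cF$ comes from $\Spec\F_q$, hence so does the semisimplification of $f_j^*\cL$. Pure lisse sheaves are geometrically semisimple \cite[Thm.~3.4.1]{De}, so $f_j^*\cL$ is geometrically constant. By the hypothesis on $\pi_1^t(U)$, the sheaf $\cL$ is geometrically constant. By (C), $\cF$ comes from $\Spec\F_q$. Then $\cE_1$ has a non-zero horizontal section by (A), a contradiction.
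\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rel}]
Suppose that $\cE$ is a counterexample. By restriction of scalars and, if needed, passage to an irreducible constituent, we may take its coefficients in $K$ or in a finite extension; the latter is reduced to the former as follows. The exponents of the restriction of scalars are the conjugates of those of $\cE$, and a semistable lattice of $\cE$ is, over $W$, an iterated self-extension in reduction. So for each $n$, the restriction of scalars $\cE_n$ of $(F^n)^*\cE$ has a semistable lattice over $W$ with Hilbert polynomial $rP_X$, by Propositions~\ref{prop:chern} and~\ref{prop:langton}. Here $r$ is the rank over $K$. It is constant on the $Y_j$, and it is not constant by Lemma~\ref{lem:F}.

For either kind of base $A$ in Proposition~\ref{prop:stack}, let $B$ be the $p$-adic completion of $\wh B[\wt a_{i\kappa}/p]$. It is topologically of finite type over $A$. Since $k$ is algebraically closed and the $a_{i\kappa}$ vanish in $k$, every semistable lattice over $W$ with Hilbert polynomial $rP_X$ is the fibre at a $W$-point of $B$.

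\medskip

We first make the residues nilpotent. Take $A=W$. By Lemma~\ref{lem:rigid}, the fibres which are constant on the $Y_j$ but not constant form a closed subscheme $T$ of $\Spec B[1/p]$. The $\cE_n$ give points $t_n:B\to W$ of $T$. Let $h_1,\dots,h_m\in B[1/p]$ be the non-leading coefficients of the characteristic polynomials of the residues. The exponents of $\cE_n$ tend to $0$, so $h_i(t_n)\to0$. As any element of $B[1/p]$ is bounded on the $t_n$, the $h_i$ do not generate the unit ideal on $T$. At a common zero, Lemma~\ref{lem:refl} gives a counterexample with nilpotent residues. Restricting scalars again, we now assume that $\cE$ has nilpotent residues and coefficients in $K$.

\medskip

We then specialize to a finite field. Spread out $(X,D)$ and the $f_j$ over a smooth $\F_p$-subalgebra $A/p$ of $k$. Lift it to $A$, and lift the inclusion to $A\to W$. A semistable lattice of $\cE$ gives a point $t:B\to W$. Replace $B$ by $B/\ker t$. Then all fibres have nilpotent residues and are constant on the $Y_j$, since these conditions are closed.

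By semicontinuity there is $h\in B$ with $t(h)\ne0$ such that $\dim H^0<r$ wherever $h\neq0$. Let $p^m$ generate $t(h)W$. Replace $B$ by the completion of $B[p^m/h]$. It still has the point $t$, and no fibre is constant any more.

The point $t$ lies over the generic point of $A/p$. So $B/p$ is faithfully flat over a dense open subset of $\Spec A/p$. Choose a closed point $s$ in this subset and lift it to $A\to W(\F_q)$. As $B$ has no $p$-torsion, $B\wh\otimes_AW(\F_q)$ is flat and non-zero. It thus has a point with values in a finite extension of $W(\F_q)$. By Lemma~\ref{lem:refl}, the fibre there is a logarithmic isocrystal on $(X_s,D_s)$ with nilpotent residues. It is constant on the $Y_{j,s}$ and not constant.

The specialization map of tame fundamental groups is surjective \cite[XIII]{SGA1}, and it is compatible with the $f_j$. So the hypothesis of the theorem holds for the geometric fibre at $s$. This contradicts Proposition~\ref{prop:finite}.
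\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

Here $k$ is algebraically closed and the coefficients are $K$. A {\it retraction} is a $\Q$-linear map $\lambda:\ol K\to\Q$ which is the identity on $\Q$ and is invariant under ${\rm Gal}(\ol K/K)$. Retractions exist: compose the normalized trace with a $\Q$-linear projection $K\to\Q$.

We pass to a Galois alteration and replace the quotient stack by a variety, using the Godeaux--Serre construction.

\begin{prop}\label{prop:equiv}
Let a finite group $H$ act faithfully on a good pair $(X',D')$, so that two translates of a component of $D'$ are equal or disjoint. Let $g:U'=X'\setminus D'\to U$ be an $H$-invariant alteration of a smooth variety, with $k(U')^H$ purely inseparable over $k(U)$. Assume that every finite \'etale covering of $U$ whose pull-back to $U'$ is tame is trivial.

Let $\cE'$ be an $H$-equivariant logarithmic isocrystal on $(X',D')$ such that the stabilizer of each $x\in U'(k)$ acts trivially on $\cE'_x$. Assume that some retraction $\lambda$ takes integer values on its exponents. Then $\cE'|_{U'}$ is constant and $H$ acts trivially on its horizontal sections. If the residues are nilpotent, the same holds for $\cE'$.
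\end{prop}

\begin{proof}
Choose a simply connected smooth projective surface $Y$ with a free action of $H$ \cite[Prop.~15]{Se}. Then $X''=(X'\times Y)/H$, with the image $D''$ of $D'\times Y$, is a good pair. The pull-back of $\cE'$ to $X'\times Y$ descends to a logarithmic isocrystal $\cE''$ on it. For each subgroup $I\subset H$ and each connected component of $(U')^I$, choose a point $x$ in that component. It gives a map $Y/I\to U''$, $y\mapsto(x,y)$, along which $\cE''$ is constant.

These maps satisfy the hypothesis of Theorem~\ref{thm:rel}. Indeed, consider a tame covering of $U''$ which splits over all of them. As $Y$ is proper and simply connected, it comes from an $H$-equivariant tame covering of $U'$. Since $\pi_1^{\et}(Y/I)=I$, the stabilizer of every point of $U'$ acts trivially on the fibre of this covering. So it descends to an \'etale covering of $U'/H$. The map $U'/H\to U$ is a finite universal homeomorphism outside codimension two in $U$. By purity of the branch locus, the covering descends to $U$. It is then trivial by assumption.

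If the residues are nilpotent, Theorem~\ref{thm:rel} shows that $\cE''$ is constant. In general we first modify $\cE''$ along $D''$. Along a component, take the generalized eigenspaces of the residue on which $\lambda$ is minimal. Their sum is defined over $K$. Replace $\cE''$ by the kernel of its projection onto this sum. This raises the exponents in question by $1$ and leaves the others unchanged. After finitely many steps, $\lambda$ is constant on the exponents along each component. After a twist by a divisor supported on $D''$, it is zero. The result is normalized, hence constant by Theorem~\ref{thm:rel}. So $\cE''|_{U''}$ is constant.

Restricting to a slice $U'\times\{y\}$, we see that $\cE'|_{U'}$ is constant, and that $\cE'$ is constant in the nilpotent case. Its horizontal sections are then those on the product with $Y$, and these are $H$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
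(1) Let $\cE$ be quasi-unipotent of rank $r$, and take an alteration as in the definition. Take a projective model of its normal closure on which the Galois group acts and which dominates the given good pair. Apply de Jong's equivariant alteration theorem \cite[Thm.~7.3]{dJ} to this model and to the complement of the preimage of $U$. We obtain $H$, $(X',D')$ and $g$ as in Proposition~\ref{prop:equiv}, such that $g^*\cE$ extends to a convergent logarithmic isocrystal $\cE'$ with nilpotent residues.

By (A), the action of $H$ on $g^*\cE$ extends to $\cE'$. Stabilizers act trivially on the fibres over $U'$, because these are fibres of $\cE$. By Proposition~\ref{prop:equiv} and (A), $g^*\cE$ has $r$ independent $H$-invariant horizontal sections. Over a dense open subset of $U$, the map $g$ is a Galois \'etale covering followed by a finite universal homeomorphism. By (B), the sections descend to this subset and extend to $U$. So $\cE$ is constant.

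\medskip

(2) Let $\cE$ be a logarithmic isocrystal on $(X,D)$, and let $\lambda$ be a retraction. By Lemma~\ref{lem:F} we may replace $\cE$ by a Frobenius pull-back, twisting $\lambda$ by the corresponding power of $\sigma$. So we may assume that $\lambda$ takes values in $\frac1N\Z$ on the exponents, with $p\nmid N$.

Kawamata's construction \cite[3.19]{EV92} gives a finite Kummer covering $g:X'\to X$, with group $H$ of order prime to $p$, such that $X'$ is smooth, $D'=g^{-1}(D)_{\rm red}$ has simple normal crossings, each $g^{-1}(D_j)_{\rm red}$ is smooth, and $N$ divides the ramification indices along $D$. A covering of $U$ which becomes tame on $U'$ is tame, hence trivial. So Proposition~\ref{prop:equiv} applies to $g^*\cE$, and $g^*\cE|_{U'}$ has a basis of $H$-invariant horizontal sections.

Since $p\nmid|H|$, the action of $H$ on the preimage of an affine open of $U$ extends to a formal lift, and the quotient of this lift is a lift of the affine open. The invariant horizontal sections therefore descend to $U$. Hence $\cE|_U$ is constant.
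\end{proof}

\end{document}
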